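\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,times}

\newenvironment{result}[1]{\par\medskip\noindent\textsc{#1.}\ \itshape}{\par\medskip}
\newenvironment{remark}{\par\medskip\noindent\textsc{Remark.}\ }{\par\medskip}
\newenvironment{proof}{\par\noindent\textsc{Proof.}\ }{\hfill$\square$\par\medskip}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hg}{\mathsf{H}}
\newcommand{\Ug}{\mathsf{U}}
\newcommand{\Ot}{\widetilde{O}}
\DeclareMathOperator{\piv}{piv}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Dgm}{Dgm}
\DeclareMathOperator{\Ord}{Ord}

\title{Homology and Robustness of Level Sets\\ Faster than Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The extended persistence diagram of a real-valued function records the homology of all its level and interlevel sets, together with the robustness of this homology. The standing worst-case bound for computing the diagram is matrix multiplication time, $O(n^\omega)$, even if the function is a $3$-dimensional image. We compute the diagram of such an image with $n$ voxels deterministically in time $O(n^{(2\omega+1)/3}\log n) = O(n^{1.915})$. For an arbitrary complex of bounded dimension with $n$ simplices, we give a randomized algorithm with running time $\Ot(n^{9/4})$, and it improves on $O(n^\omega)$ for every $\omega>2$. Conditional lower bounds indicate that the exponents cannot be pushed below $5/3$ and $2$, respectively.
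\end{abstract}

\section{Introduction}
\label{sec1}

Bendich, Edelsbrunner, Morozov and Patel \cite{BEMP13} reduce a long list of questions about a function $f:\X\to\R$ to counting points in one picture. Their point calculus reads the homology of every level and interlevel set off the extended persistence diagram, and it does the same for the well groups, which single out the classes that no small perturbation can remove. Given the diagram, each question takes logarithmic time. The whole cost therefore lies in constructing the diagram, and this cost is our subject.

The problem is as old as persistence. For a complex with $n$ simplices, the original algorithm \cite{ELZ02} takes cubic time in the worst case \cite{Mor05}. Milosavljevi\'c, Morozov and Skraba \cite{MMS11} lowered the bound to $O(n^\omega)$, where $\omega<2.372$ is an exponent for matrix multiplication. To our knowledge, no better worst-case bound for the entire diagram is known. This is so even for $3$-dimensional images, the application that motivates \cite{BEK10,BEMP13}. Writing $\Ot$ for bounds that ignore polylogarithmic factors,
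\begin{enumerate}
\item[I.] we compute the diagram of a $3$-dimensional image with $n$ voxels in subquadratic time, namely $O(n^{(2\omega+1)/3}\log n)$, and more generally the diagram of any function on a complex with a tree decomposition of width $w$ in time $O(nw^{\omega-1}\log n)$, and
\item[II.] we compute the diagram of any function on any complex of bounded dimension in randomized time $\Ot(n^{3-1/(\omega-1)})$, and also in randomized time $\Ot(n^{9/4})$.
\end{enumerate}
Both results give the exact diagram and hold for every coefficient field. The gain in II does not depend on the present value of $\omega$, since $\omega-(3-\frac{1}{\omega-1})=\frac{(\omega-2)^2}{\omega-1}$. Even with schoolbook matrix multiplication, the exponents in I and II are $7/3$ and $5/2$.

One might hope for nearly linear time, at least for images. As evidence against this,
\begin{enumerate}
\item[III.] we show that the $k$-Cycle Hypothesis excludes every exponent below $2$ for general complexes and every exponent below $4/3$ for $3$-dimensional images, and
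\item[IV.] we show that an exponent below $5/3$ for $3$-dimensional images would give the ranks of arbitrary sparse matrices in subquadratic amortized time.
\end{enumerate}
The thresholds $5/3$ and $2$ are the limits of the exponents in I and II as $\omega$ goes to $2$.

The closest earlier algorithms are output-sensitive. Chen and Kerber \cite{ChKe13} locate the points of high persistence by rank computations, paying for each point separately. Kerber, Sheehy and Skraba \cite{KSS16} combine this method with nested dissection \cite{LRT79} and so beat matrix multiplication for complexes with small separators and few persistent classes. However, an image can have a linear number of persistent classes. The underlying obstacle is that fast methods for sparse matrices choose their own order of elimination, while persistence prescribes one. We get around it by never writing down a partially reduced matrix. Every subproblem is obtained from one fixed linear space by setting some coordinates to zero and forgetting others, and neither operation depends on an order.

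\paragraph{Outline.}
Section \ref{sec2} collects what we use about diagrams and matrices. Section \ref{sec3} describes the recursion shared by both algorithms. Section \ref{sec4} implements it for images and complexes of small width, and Section \ref{sec5} does so for general complexes. Section \ref{sec6} proves the lower bounds, and Section \ref{sec7} states what remains open.

\section{Background}
\label{sec2}

We first translate the topological problem into one about matrices, and we then list the tools from computer algebra on which we rely.

\subsection{Diagrams}

Throughout, $K$ is a simplicial complex with $n$ simplices whose dimension is bounded by a constant, $\X$ is its underlying space, and $f:\X\to\R$ is linear on each simplex. A \emph{$d$-dimensional image} is a function on the integer points, or \emph{voxels}, of a box in $\R^d$, extended over the Freudenthal triangulation. Its numbers of voxels and of simplices differ by a constant factor. Homology has coefficients in a fixed field $\F$. Field operations and comparisons of function values take unit time.

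\paragraph{Pivots and pairs.}
Let $R$ be a finite, totally ordered set. The \emph{pivot} of a non-zero vector in $\F^R$ is the last index at which it is non-zero. For a subspace $W\subseteq\F^R$, we write $\piv W$ for the set of pivots of its non-zero vectors. This set has $\dim W$ elements and grows with $W$.

Now let $A$ be a matrix with ordered sets $R$ of rows and $C$ of columns, and let $W_j$ be the span of the columns up to and including $j$. We call $(i,j)$ a \emph{pair} of $A$ if $j$ is the first column with $i\in\piv W_j$. The pairs are the positions of the lowest non-zero entries after the usual left-to-right reduction. The number of pairs with $i\ge i_0$ and $j\le j_0$ is the rank of the submatrix formed by these rows and columns \cite{CEM06}. In particular, the pairs do not change if we extend the field.

\paragraph{Extended persistence.}
Put $\X_a=f^{-1}(-\infty,a]$ and $\X^a=f^{-1}[a,\infty)$. The extended persistence diagram, $\Dgm(f)$, records births and deaths along the groups $\Hg(\X_a)$ for increasing $a$, followed by the groups $\Hg(\X,\X^a)$ for decreasing $a$ \cite{CEH09}. We write $\Ord_p(f)$ for the $p$-dimensional points whose birth and death both belong to the first half.

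To compute the diagram, take two generators, $\sigma$ and $\hat\sigma$, for each simplex, with the usual boundary for $\sigma$ and with $\partial\hat\sigma=\sigma-\widehat{\partial\sigma}$. List first the $\sigma$ by increasing maximum of $f$ and then the $\hat\sigma$ by decreasing minimum of $f$, breaking ties so that faces come first. The resulting \emph{boundary matrix}, $D$, has $2n$ rows, $2n$ columns, and a bounded number of non-zero entries per column, all equal to $\pm1$. Replacing the indices in its pairs by function values, and discarding the ordinary and relative points on the diagonal, we get $\Dgm(f)$; see \cite{CEH09}. After $O(n\log n)$ time for sorting, our task is thus to find the pairs of $D$.

\paragraph{Point calculus.}
For an interval $I$ and a radius $r$, the well group $\Ug_p(r)$ consists of the $p$-dimensional classes carried by $h^{-1}(I)$ for every $h$ with $\|h-f\|_\infty\le r$; see \cite{BEMP13} for the definition and \cite{FrKr16} for the proper choice of homology theory. Assume that the endpoints of $I$ and their shifts by $\pm r$ are regular values. By the Interlevel Set Lemma, the Interval Formula and the Image Lemma in \cite{BEMP13}, the ranks of $\Hg_p(f^{-1}(I))$ and $\Ug_p(r)$ are the numbers of points of $\Dgm(f)$ in a constant number of axis-parallel rectangles. Orthogonal range counting supplies them in time $O(\log n)$, after $O(n\log n)$ preprocessing. Every upper bound in this paper is therefore also a bound on the time to prepare for all such queries.

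\subsection{Matrices}

\paragraph{Dense matrices.}
We fix any $\omega\in(2,3]$ such that two $m\times m$ matrices can be multiplied in time $O(m^\omega)$. The same time suffices to compute reduced echelon forms and kernels \cite{IMH82,JPS13}. Hence, for subspaces of $\F^m$ given by bases, it suffices to compute pivot sets, intersections and coordinate projections. By \cite{VXXZ24}, we may take $\omega=2.372$, and an $m\times m^2$ matrix can be multiplied with an $m^2\times m$ matrix in time $O(m^{3.252})$.

\paragraph{Sparse matrices.}
Let $M$ be a $\nu\times\nu$ matrix with $O(\nu)$ non-zero entries over the finite field $\F_q$. Random field elements are uniform and independent. Each of the first three statements below fails with probability $O(\nu^2/q)$.
\begin{enumerate}
\item[(S1)] The rank of $M$ can be computed in time $\Ot(\nu^2)$ \cite{Wie86,KaSa91}.
\item[(S2)] If $U$ and $L$ are random upper and lower triangular Toeplitz matrices with unit diagonals, then the leading principal minors of $UML$ of orders $1,\dots,\rank M$ are non-zero \cite{KaSa91}.
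\item[(S3)] If a square matrix $B$ of order at most $\nu$ has only non-zero leading principal minors, and $\Delta$ is a random diagonal matrix, then $B\Delta$ is invertible and has pairwise distinct eigenvalues in the algebraic closure \cite{Wie86}.
\item[(S4)] Multiplying a vector with a Toeplitz matrix of order $\nu$, and solving a non-singular Hankel system of order $\nu$, both take time $\Ot(\nu)$ \cite{BGY80}.
\end{enumerate}

\section{Combinatorics of Pivots}
\label{sec3}

In this section, we reduce the computation of pairs to that of pivot sets. For explicitly stored matrices, the reduction is the familiar recursive elimination with Schur complements \cite{IMH82,DPS17}. We restate it in a form that does not refer to the entries.

\paragraph{Minors.}
Let $V\subseteq\F^E$ be a subspace. For $Z\subseteq E$, let $V\backslash Z\subseteq\F^{E-Z}$ consist of the vectors of $V$ that vanish on $Z$. For $Y\subseteq E$, let $V/Y\subseteq\F^{E-Y}$ be the projection of $V$ that forgets the coordinates in $Y$. Operations on disjoint sets commute, so any sequence of them produces a space of the form $V\backslash Z/Y$. As in matroid theory, we call it a \emph{minor} of $V$.

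\begin{result}{Pivot Lemma}
Let $W$ be a subspace of $\F^R$, and let $S,Y,Z\subseteq R$.
\begin{enumerate}
\item[(i)] If $Z\subseteq\piv W$, then $\piv(W\backslash Z)=\piv W-Z$.
\item[(ii)] If $Y\cap\piv W=\emptyset$, then $\piv(W/Y)=\piv W$.
\item[(iii)] $\piv(W\backslash(R-S))\ \subseteq\ S\cap\piv W\ \subseteq\ \piv(W/(R-S))$.
\item[(iv)] If $Y,S,Z$ partition $R$ into intervals, in this order, then $S\cap\piv W=\piv(W\backslash Z/Y)$.
\end{enumerate}
\end{result}
\begin{proof}
The reduced echelon form gives a basis $\{y^i\}$ of $W$, indexed by $\piv W$, in which $y^i$ has pivot $i$ and vanishes at all other elements of $\piv W$. In (i), the $y^i$ with $i\notin Z$ form a basis of $W\backslash Z$. In (ii), the projection preserves the pivot of every non-zero vector of $W$. For (iii), a vector supported in $S$ has its pivot in $S$, and a vector with pivot in $S$ keeps this pivot when projected to $S$. For (iv), a vector has its pivot in $S$ iff it vanishes on $Z$ but not on $S$.
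\end{proof}

\paragraph{Splitting a matrix.}
We represent a matrix $A:\F^C\to\F^R$ by its \emph{graph}, the subspace $\{(x,Ax)\}$ of $\F^{C\sqcup R}$. The next lemma divides the rows as well as the columns between two independent subproblems.

\begin{result}{Splitting Lemma}
Let $V$ be the graph of a surjective matrix $A$, and cut $C$ into an initial segment $C_1$ and the remaining segment $C_2$. Put
\[
R_1=\piv(V\backslash C_2/C_1),\qquad R_2=R-R_1,\qquad
V_1=V\backslash C_2/R_2,\qquad V_2=V\backslash R_1/C_1 .
\]
Then $V_1$ and $V_2$ are the graphs of surjective matrices $A_1:\F^{C_1}\to\F^{R_1}$ and $A_2:\F^{C_2}\to\F^{R_2}$, and the pairs of $A$ are those of $A_1$ together with those of $A_2$.
\end{result}
\begin{proof}
The space $W=V\backslash C_2/C_1$ is the span of the columns in $C_1$. It projects isomorphically onto $\F^{R_1}$, so $\F^R=W\oplus\F^{R_2}$.

The space $V_1$ is the graph of the submatrix $A_1$ with rows $R_1$ and columns $C_1$, which is therefore surjective. For $j\in C_1$, its columns up to $j$ span $W_j/R_2$. Since $\piv W_j\subseteq R_1$, part (ii) of the Pivot Lemma gives $\piv(W_j/R_2)=\piv W_j$. Hence $A$ and $A_1$ have the same pairs in the columns of $C_1$.

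A vector $(x,y)\in\F^{C_2}\oplus\F^{R_2}$ lies in $V_2$ iff $y-Ax\in W$. Thus $V_2$ is the graph of the map $A_2$ that sends $x$ to the component of $Ax$ in the second summand of $W\oplus\F^{R_2}$. This map is surjective because $A$ is. For $j\in C_2$, we have $W\subseteq W_j$, so the columns of $A_2$ up to $j$ span $W_j\cap\F^{R_2}=W_j\backslash R_1$. By part (i), the pivot set of this space is $\piv W_j-R_1$. Hence $A$ and $A_2$ have the same pairs in the columns of $C_2$.
\end{proof}

\paragraph{The recursion.}
Let $\Gamma$ be the graph of the boundary matrix $D$, and let $1\le b\le 2n$ be a threshold. We begin by computing the pivot set of the column space $\Gamma/C$ and forgetting all other rows. By part (ii) of the Pivot Lemma, this preserves the pairs and makes the matrix surjective. We then apply the Splitting Lemma recursively, always cutting the columns in half, until at most $b$ columns are left. The recursion has three properties that we will use.
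\begin{enumerate}
\item[(R1)] Every space that occurs is a minor of $\Gamma$.
\item[(R2)] By surjectivity, a subproblem with $m$ columns has at most $m$ rows.
\item[(R3)] There are $O(\log n)$ levels, the subproblems on one level have disjoint sets of columns, and there are $O(n/b)$ final subproblems.
\end{enumerate}
Once we have a basis for the graph of a final subproblem, we get its pairs in time $O(b^\omega)$. Indeed, continuing the recursion with dense linear algebra takes time $T(m)=2T(m/2)+O(m^\omega)$, and a surjective matrix with one column has a pair iff it has a row.

\section{Complexity of Images}
\label{sec4}

We now find a representation of subspaces that survives the passage to minors and whose size is proportional to the number of remaining coordinates.

A \emph{tree decomposition of $K$ of width $w\le n$} is a tree with $O(n)$ nodes, each holding a \emph{bag} of at most $w$ simplices. We require that the bags containing a given simplex form a non-empty subtree, and that a simplex shares a bag with each of its facets. No relation between the decomposition and the function is assumed.

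\paragraph{Networks.}
A \emph{network of width $w$} on a set $E$ is a tree of maximum degree at most three, with the following data. Each element of $E$ is a \emph{terminal} of exactly one node, and each node has at most $w$ terminals. Each edge carries at most $w$ auxiliary coordinates, its \emph{wires}. Each node stores a basis of its \emph{local space}, a subspace of the assignments of field elements to its terminals and to the wires of its edges. The network \emph{represents} the space of all vectors in $\F^E$ that extend to the wires so that their restriction to each node lies in the local space. In coding theory, this is known as a tree realization \cite{For01,Kas09}.

Two operations are immediate. First, we get a network for a minor by setting terminals to zero, or forgetting them, in the local spaces. This takes time $O(w^\omega)$ per node. Second, we can \emph{contract} an edge without changing the represented space: we take the assignments that satisfy the conditions of both endpoints and forget the wires of the edge. This takes time $O(w^\omega)$. Contractions keep the network small.

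\begin{result}{Contraction Lemma}
Suppose $m$ terminals are distributed over a tree of maximum degree at most three, with at most $w$ at each node. Contract edges for as long as this is possible without violating either bound. Then at most $\max\{1,8m/w\}$ nodes remain.
\end{result}
\begin{proof}
Suppose $\nu\ge2$ nodes remain. More than half of them have degree at most two. Let each of these choose a neighbor. Contracting the edge between the two would respect the bound on the degree, so together they have more than $w$ terminals. Every node belongs to at most four such couples, which gives $w\nu/2<4m$.
\end{proof}

A contraction affects the eligibility of at most three edges, so the bookkeeping takes linear time in the size of the tree.

\begin{result}{Network Lemma}
From a tree decomposition of $K$ of width $w$, we can construct in time $O(nw^{\omega-1})$ a network of width $4w$ with $O(n/w)$ nodes that represents $\Gamma$.
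\end{result}
\begin{proof}
In every bag, replace each simplex $\sigma$ by the two rows and two columns of $D$ that belong to $\sigma$ and $\hat\sigma$. The row and the column of each non-zero entry now share a bag. Duplicate bags to make the degrees at most three, root the tree, and make each row and each column a terminal of the highest node whose bag contains it. Give each edge one wire for every index common to the bags at its ends. Assign each non-zero entry to the lower of the two nodes at which its row and column are terminals; the bag of this node contains both. Then apply the Contraction Lemma, with $4w$ in place of $w$, to the bare tree, passing terminals and entries to the merged nodes. All this takes time $O(nw)$ and leaves $O(n/w)$ nodes.

The row and the column of an entry assigned to a node each appear there as a terminal or as a wire to the parent. We define the local space by two kinds of equations. For a column $j$, all coordinates that stand for $j$ at the node have a common value, $x_j$. For a row $i$, the terminal or the wire to the parent equals the sum of the wires for $i$ from the children, plus $\sum D_{ij}x_j$ taken over the entries assigned to the node. The first kind spreads $x_j$ over the subtree of $j$. The second kind accumulates $(Dx)_i$ over the subtree of $i$ and delivers it at the terminal. Hence the network represents $\Gamma$. Each local basis takes time $O(w^\omega)$.
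\end{proof}

\paragraph{Settling a node.}
The order of the terminals is unrelated to the tree, so we cannot process them from first to last. Instead, we observe that a node can decide for most of its terminals whether they are pivots, whatever the rest of the network looks like. This is a linear analogue of the way Eppstein \cite{Epp94} discards and contracts edges when he maintains a minimum spanning tree.

\begin{result}{Settling Lemma}
If $W\subseteq\F^R$ is represented by a network of width $w$ with $\nu$ nodes, then $\piv W$ can be computed in time $O(\nu w^\omega)$, for any order of $R$.
\end{result}
\begin{proof}
Consider a node with set of terminals $S$, set of incident wires $X$, and local space $\Lambda$. Put $W^-=\Lambda\backslash X$ and $W^+=\Lambda/X$. A vector in $W^-$ extends by zero to the entire network, and every vector in $W$ restricts to one in $W^+$. In other words, $W^-\subseteq W\backslash(R-S)$ and $W/(R-S)\subseteq W^+$. Part (iii) of the Pivot Lemma gives
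\[
\piv W^-\ \subseteq\ S\cap\piv W\ \subseteq\ \piv W^+ .
\]
To \emph{settle} the node, we report the terminals in $\piv W^-$ as pivots and set them to zero, and we forget the terminals in $S-\piv W^+$. By parts (i) and (ii), the pivots of the new represented space are exactly the pivots of $W$ not yet reported. The number of terminals left at the node is
\[
\dim W^+-\dim W^-\ \le\ \dim\Lambda-\dim W^-\ \le\ |X| .
\]

Now repeatedly contract an edge that ends at a leaf, and settle the merged node. This node has degree at most two, so it is left with at most $2w$ terminals. By induction, no node ever has more than $4w$ terminals, and each step takes time $O(w^\omega)$. The last node has no wires, so settling it decides all remaining terminals.
\end{proof}

\paragraph{Computing the diagram.}
We have all the ingredients for the first main result.

\begin{result}{Width Theorem}
Given a tree decomposition of $K$ of width $w$, the extended persistence diagram of $f$ can be computed deterministically in time $O(nw^{\omega-1}\log n)$.
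\end{result}
\begin{proof}
Build the network for $\Gamma$ and run the recursion with threshold $b=w$. The initial pivot set takes time $O(nw^{\omega-1})$ by the Settling Lemma. We store each subproblem as a network of width $4w$ to which the Contraction Lemma has been applied. By (R2), a subproblem with $m$ columns then has $O(1+m/w)$ nodes.

Suppose $m>w$. We form the minor $V\backslash C_2/C_1$ on a copy of the network and get $R_1$ from the Settling Lemma. We then form $V_1$ and $V_2$ on two further copies and contract both. Each of these steps takes time $O(w^\omega)$ per node, which adds up to $O(mw^{\omega-1})$. If $m\le w$, the network has a constant number of nodes. Contracting all edges gives a basis of the graph, and hence the pairs, in time $O(w^\omega)$. Summing with the help of (R3) gives the bound.
\end{proof}

\begin{result}{Image Theorem}
For fixed $d$, the extended persistence diagram of a $d$-dimensional image with $n$ voxels can be computed deterministically in time $O(n^{\omega-(\omega-1)/d}\log n)$. For $d=3$, this is $O(n^{(2\omega+1)/3}\log n)$, which is $O(n^{1.915})$ for $\omega=2.372$.
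\end{result}
\begin{proof}
Cut the box into closed slabs of unit thickness, perpendicular to its longest side, and let the simplices in each slab form a bag. These bags are arranged along a path and form a tree decomposition of width $O(n^{1-1/d})$. Now apply the Width Theorem.
\end{proof}

\begin{remark}
If the graph of vertices and edges of $K$ has a tree decomposition with bags of bounded size, we add to each bag the simplices it spans and get the diagram in time $O(n\log n)$. Note also that the proofs use only the pattern of non-zero entries of $D$. They apply equally to cubical complexes and to filtrations that do not come from a piecewise linear function.
\end{remark}

\section{Complexity of General Functions}
\label{sec5}

A general complex has no small separators, and we cannot compress the subproblems. Instead, we remember for each minor only the two sets that define it, and we return to the sparse matrix $D$ whenever we need information.

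\paragraph{Extracting a minor.}
It turns out that a fairly large minor costs no more than a single rank computation. We obtain it from the factorization of an inverse into two Krylov matrices and the inverse of a Hankel matrix, which is used in block form in \cite{EGGSV07}. Write $\mu(b,n)$ for the time to multiply a $b\times n$ with an $n\times b$ matrix.

\begin{result}{Extraction Lemma}
Over $\F_q$, a basis of any minor of $\Gamma$ with $b$ coordinates can be computed in time $\Ot(n^2)+O(\mu(b,n)+b^\omega)$, with failure probability $O(n^2/q)$.
\end{result}
\begin{proof}
The space $\Gamma$ is the kernel of $[\,D\mid -I\,]$, and setting coordinates to zero deletes columns of this matrix. The minor is therefore the projection of $\ker M$ to a set $S$ of $b$ columns, for a matrix $M$ with $O(n)$ non-zero entries. Adding zero rows, and zero columns outside $S$, we make $M$ square of order $\nu=4n$. Let $M_S$ consist of the columns in $S$, and let $M_0$ be $M$ with these columns replaced by zero. We compute $\rho=\rank M_0$ by (S1), and we note that $\rank M\le\rho+b\le\nu$.

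Choose $U$ and $L$ as in (S2) and a random diagonal matrix $\Delta$. In what follows, we assume a constant number of events, each of which fails with probability $O(n^2/q)$. Let $U'$ consist of the first $\rho+b$ rows of $U$. By (S2) applied to $M$, the matrix $U'M$ has the same rank as $M$, and hence the same kernel. So $x\in\F_q^S$ belongs to the minor iff $U'M_Sx$ lies in the column space of $U'M_0$. Write
\[
U'M_0L\Delta=\begin{pmatrix}B&*\\ P&*\end{pmatrix},\qquad
U'M_S=\begin{pmatrix}Q\\ G\end{pmatrix},
\]
with $B$ square of order $\rho$ and $G$ square of order $b$. By (S2) applied to $M_0$, and by (S3), the matrix $B$ is invertible and has distinct eigenvalues. The first $\rho$ columns of the left matrix are thus a basis of the column space of $U'M_0$. It follows that the minor is
\[
\ker\,(G-PB^{-1}Q).
\]
All of $B,P,Q,G$ are blocks of products of Toeplitz, diagonal and sparse matrices. We do not write them down, but by (S4) we can apply each of them and its transpose to a vector in time $\Ot(n)$. In particular, we get the entries of $G$ in time $\Ot(bn)$.

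It remains to compute $PB^{-1}Q$, where we may assume $\rho>0$. Choose random vectors $u$ and $v$. Let $K_v$ have the columns $B^jv$, and let $K_u$ have the rows $u^TB^i$, for $0\le i,j<\rho$. Since $B$ has distinct eigenvalues, $\det K_v$ and $\det K_u$ are non-zero polynomials of degree $\rho$ in $v$ and in $u$. Both matrices are therefore invertible, except with probability at most $2\rho/q$. The matrix $H=K_uBK_v$ has the entries $u^TB^{i+j+1}v$, so it is a non-singular Hankel matrix, and
\[
PB^{-1}Q=(PK_v)\,H^{-1}\,(K_uQ).
\]
We get $PK_v$, $K_uQ$ and the entries of $H$ from $O(n)$ matrix-vector products, in time $\Ot(n^2)$. By (S4), applying $H^{-1}$ to the $b$ columns of $K_uQ$ takes time $\Ot(bn)$. One product of a $b\times\rho$ with a $\rho\times b$ matrix and one kernel of order $b$ complete the computation.
\end{proof}

\paragraph{Computing the diagram.}
The recursion needs only $\Ot(n/b)$ extractions, which gives the second main result.

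\begin{result}{Sparse Theorem}
Over any fixed field, the extended persistence diagram of $f$ can be computed, with error probability $O(1/n)$, in time $\Ot(n^{3-1/(\omega-1)})$ and also in time $\Ot(n^{9/4})$.
\end{result}
\begin{proof}
The entries of $D$ are integers, so its pairs depend only on the characteristic. If the characteristic is positive, we work in a finite field of that characteristic with $q=\Theta(n^5)$ elements. In characteristic zero, we work modulo a random prime $q$ between $n^5$ and $2n^5$. To justify this, recall that the pairs are determined by the ranks of $O(n^2)$ submatrices, and pick a non-zero subdeterminant of largest order in each. By Hadamard's inequality, it has absolute value $2^{O(n)}$. Hence only $O(n^3)$ of the $\Omega(n^5/\log n)$ candidate primes can change a pair. In both cases, an operation in $\F_q$ takes polylogarithmic time.

Run the recursion with threshold $b$, storing each space as a minor of $\Gamma$, as permitted by (R1). To compute the pivot set of a space with $m$ coordinates, cut these into $\lceil m/b\rceil$ intervals of length at most $b$. By part (iv) of the Pivot Lemma, the pivots in one interval are those of a minor of $\Gamma$ with at most $b$ coordinates, which we extract. For a final subproblem, we extract the graph itself, which has at most $2b$ coordinates. By (R2) and (R3), there are $O((n/b)\log n)$ extractions, each followed by dense work that takes time $O(b^\omega)$. We use new random elements each time, so all extractions succeed except with probability $O(n^3\log n/q)$. The total time is
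\[
\Ot\Big(\frac nb\,\big(n^2+\mu(b,n)+b^\omega\big)\Big).
\]

Cutting the factors into squares gives $\mu(b,n)=O(nb^{\omega-1})$, and we also have $b^\omega=O(nb^{\omega-1})$. With $b=\lceil n^{1/(\omega-1)}\rceil$, we get the first bound. For the second, take $b=\lceil n^{3/4}\rceil$. A matrix product of format $(n^{3/4},n,n^{3/4})$ is the tensor product of one of format $(n^{1/2},n^{1/2},n^{1/2})$ and one of format $(n^{1/4},n^{1/2},n^{1/4})$. Its exponent is therefore at most $2.372/2+3.252/4=1.999$. Hence $\mu(b,n)$ and $b^{2.372}$ are both $O(n^2)$, and the total is $\Ot(n^{9/4})$.
\end{proof}

\begin{remark}
The proof applies to the boundary matrix of any filtration whose cells have boundedly many facets. Dey and Hou \cite{DeHo22} reduce zigzag persistence for a sequence of $n$ insertions and deletions of simplices to such a filtration with $O(n)$ cells. In bounded dimension, the bounds of the Sparse Theorem thus hold for zigzag persistence as well.
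\end{remark}

\section{Hardness of Diagrams}
\label{sec6}

Edelsbrunner and Parsa \cite{EdPa14} show that computing Betti numbers is as hard as computing the rank of one sparse matrix. We show that a diagram can follow the rank of a matrix through a long sequence of changes, and that this is possible inside a small image. In this section, $\F=\F_2$.

\paragraph{Switching equations.}
A \emph{bounded system of size $N$} is a homogeneous linear system with at most $N$ equations and $N$ unknowns, in which each equation contains a bounded number of unknowns and each unknown occurs in a bounded number of equations. Initially, all equations are on. A \emph{schedule} is a sequence of $T$ steps, each of which switches one equation off or on. The \emph{switching problem} asks for the dimension of the solution space of the equations that are on, after every step.

\begin{result}{Switching Lemma}
The switching problem reduces to computing $\Ord_1(f)$ for a function on a $2$-dimensional complex with $O(N+T)$ simplices. If each equation is switched $O(\sqrt N)$ times, it also reduces to computing $\Ord_1(f)$ for a $3$-dimensional image with $O(N^{3/2})$ voxels. Both reductions take time linear in these bounds.
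\end{result}
\begin{proof}
We first make the changes monotone. To switch off the equation $\ell(x)=0$, we add a new unknown and change it to $\ell(x)+z_1=0$. To switch it on again, we add the equation $z_1=0$. To switch it off again, we add an unknown and change the last equation to $z_1+z_2=0$, and so on. In every state, all $z_i$ equal $\ell(x)$, and they are forced to vanish iff the equation is on. Each step adds one row or one column. We thus get matrices $M_0,M_1,\dots,M_T$, each a submatrix of the next, such that $\ker M_t$ is isomorphic to the solution space after step $t$. It suffices to find their ranks. Let $\theta$ denote the step at which a row or column appears, with $\theta=0$ for those of $M_0$. The bipartite graph of non-zero entries of $M_T$ is that of $M_0$ with a path attached to each row.

\smallskip
\emph{The complex.} Take a bouquet with one circle per row of $M_T$. For each non-zero column, attach a disk along the circles of its non-zero entries. Let the base point enter first, each circle at the value $-\theta-1$, and each disk at the value $\theta+1$. Triangulate with a constant number of simplices per circle and disk, subdivide barycentrically, and give each barycenter the value at which its simplex enters. The sublevel sets of the resulting function retract onto the stages of the filtration. Hence $\rank M_t$ is the number of points of $\Ord_1(f)$ with birth at least $-t-1$ and death at most $t+1$.

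\smallskip
\emph{The image.} We begin by drawing the graph of $M_0$, in the manner of Kolmogorov and Barzdin \cite{KoBa67}. Give each vertex a box of constant size, and arrange the boxes in a square array of side $O(\sqrt N)$ directly below the plane $z=0$. On the top face of each box, reserve for each incident edge its own \emph{port}, a point with even coordinates. An edge with ports $(x,y)$ and $(x',y')$ receives an integer level $\lambda\ge1$ and follows the path through
\begin{gather*}
(x,y,0),\quad (x,y,2\lambda),\quad (x,y+1,2\lambda),\quad (x'+1,y+1,2\lambda),\\
(x'+1,y+1,2\lambda+1),\quad (x'+1,y',2\lambda+1),\quad (x',y',2\lambda+1),\quad (x',y',0).
\end{gather*}
Outside the first and last segments, every integer point on the path has an odd first or second coordinate. Two paths can therefore meet only if they have the same level and agree in $y$ or in $x'$. Each edge agrees in this way with $O(\sqrt N)$ others, so a greedy choice among $O(\sqrt N)$ levels makes the paths disjoint.

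Put a ring into each box. For each edge, extend the disk spanned by the ring of the column by a thin band along the path, and let the ring of the row pierce the end of this band once. The curve of the column is the boundary of the extended disk. Below the ring of each row, hang a vertical chain of $O(\sqrt N)$ rings, one for each vertex of the attached path, with consecutive rings linked once. We now have a closed curve for each row and each column, and the linking numbers of rows with columns, taken modulo two, form the matrix $M_T$.

Only finitely many local patterns occur. After refining the grid by a constant factor, we may thus assume that the curves follow grid lines and that their non-adjacent segments are at least three steps apart. They lie in the interior of a cube $\X$ of side $O(\sqrt N)$. The subcomplex spanned by the voxels on a curve consists of the curve and at most one triangle per corner, so it collapses to the curve.

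Set $f=T+1-\theta$ on the curve of a row, $f=-(T+1-\theta)$ on the curve of a column, and $f=0$ at all other voxels. Let $r=T+\frac12-t$. Then $\X_{-r}$ retracts onto the curves of the columns of $M_t$, and $\X_r$ is the complement of an open regular neighborhood of the curves of the rows of $M_t$. By Alexander duality, the linking numbers with the latter curves are coordinates on $\Hg_1(\X_r)$. The map $\Hg_1(\X_{-r})\to\Hg_1(\X_r)$ is therefore given by $M_t$. Since the cube is contractible, $\rank M_t$ is the number of points of $\Ord_1(f)$ with birth below $-r$ and death above $r$.

\smallskip
In both constructions, the regions for different $t$ are nested, so one pass over the diagram gives all ranks.
\end{proof}

\paragraph{Detecting cycles.}
The \emph{$k$-Cycle Hypothesis} \cite{AHRVW19} states that for every $\varepsilon>0$ there is a $k$ such that no algorithm, randomized or not, decides in time $O(m^{2-\varepsilon})$ whether a directed graph with $m$ edges has a cycle of length $k$.

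\begin{result}{Cycle Theorem}
Assume the $k$-Cycle Hypothesis, and let $\varepsilon>0$. Then $\Ord_1(f)$ cannot be computed in time $O(n^{2-\varepsilon})$ for functions on $2$-dimensional complexes, nor in time $O(n^{4/3-\varepsilon})$ for $3$-dimensional images.
\end{result}
\begin{proof}
Fix $k$ and a graph with $m$ edges and no isolated vertices. Following \cite{AYZ95}, color the vertices at random with $\Z/k$ and keep only the edges that increase the color by one. Split each vertex $v$ of color $0$ into a source $v$ and a sink $v'$, so that every path from $v$ to $v'$ gives a cycle of length $k$. Then delete each edge with probability $\frac12$. The parity of the number of paths from $v$ to $v'$ is a multilinear polynomial of degree $k$ in these coin flips. If the polynomial is non-zero, it takes the value $1$ with probability at least $2^{-k}$. Hence, if the graph has a cycle of length $k$, some parity is odd with probability at least $(2k)^{-k}$. Otherwise, all parities are even.

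Take one unknown per vertex. Require that the unknown at each vertex other than a source be the sum of those at its in-neighbors, and that the unknowns at all sources and sinks vanish. Introducing copies and partial sums turns this into a bounded system of size $O(m)$. Switch off the equations $x_{v'}=0$ for all sinks. Then, for each source $v$ in turn, switch off $x_v=0$, switch on $x_{v'}=0$, and undo both steps. After the first two of these four steps, the solution space is zero iff the number of paths from $v$ to $v'$ is odd. No equation is switched more than three times. The Switching Lemma now gives a complex of size $O(m)$ and an image of size $O(m^{3/2})$. After a constant number of repetitions, either of the two excluded algorithms would detect cycles of length $k$ with an exponent below $2$ that does not depend on $k$.
\end{proof}

\paragraph{Many matrices in one image.}
The last proof switches each equation three times, while the image has room for about $\sqrt N$ switches. Using all of them explains the exponent in the Image Theorem.

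\begin{result}{Batch Theorem}
Suppose that $\Ord_1(f)$ can be computed in time $O(n^\alpha)$ for $3$-dimensional images, with $\alpha\ge1$. Then the ranks of any $\lceil\sqrt N\rceil$ matrices over $\F_2$, each with at most $N$ non-zero entries, can be computed in time $\Ot(N^{(3\alpha-1)/2})$ per matrix.
\end{result}
\begin{proof}
Deleting zero rows and columns and adding identity blocks, we may assume that $N$ is a power of two and that each matrix has exactly $N$ non-zero entries and no zero row or column. We describe one bounded system that can be switched to the kernel of any such matrix $A$.

There are unknowns $x_1,\dots,x_N$ for the non-zero entries listed column by column, unknowns $y_1,\dots,y_N$ for the same entries listed row by row, and unknowns $s_1,\dots,s_N$ for partial sums. We connect the $x_e$ to the $y_e$ by a Bene\v s permutation network \cite{Wak68}, with an unknown for each connection. It has $O(N\log N)$ gates, and it can be set to any permutation in time $O(N\log N)$. A gate with inputs $p,p'$ and outputs $o,o'$ contributes the equations $o=p$, $o'=p'$, $o=p'$ and $o'=p$. Finally, we include all equations of the forms
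\[
x_e=x_{e+1},\qquad s_e=y_e,\qquad s_e=s_{e-1}+y_e,\qquad s_e=0 .
\]

Given $A$, we turn on two equations per gate, so that the network matches the two lists of entries. We turn on the first displayed equation if $e$ and $e+1$ lie in the same column, the second if $e$ begins a row, the third if it does not, and the fourth if $e$ ends a row. All other equations are off. The solution space is then isomorphic to $\ker A$.

Passing from one matrix to the next switches each equation at most once. By the Switching Lemma, one image with $O((N\log N)^{3/2})$ voxels gives all ranks. The total time is $\Ot(N^{3\alpha/2})$, which we divide among $\lceil\sqrt N\rceil$ matrices.
\end{proof}

For $\alpha=(2\omega+1)/3$, the exponent in the Batch Theorem is exactly $\omega$. A deterministic polynomial improvement of the Image Theorem would thus give a deterministic algorithm that beats dense elimination on batches of unrelated sparse matrices. For $\alpha<5/3$, the exponent drops below $2$, which would improve, for batches, on the quadratic bound (S1) that goes back to Wiedemann. We know of no algorithm of either kind.

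\section{Discussion}
\label{sec7}

Matrix multiplication time is not the limit for computing persistence diagrams, unless it is itself essentially quadratic. For $3$-dimensional images, the full point calculus of \cite{BEMP13}, covering the homology and robustness of every level and interlevel set, is available after subquadratic preprocessing. Both algorithms rest on the observation that the pairs can be found from pivot sets of minors.

Our bounds concern the worst case, and we make no claim about speed in practice. We compute the diagram but not representative cycles. The lower bounds are conditional, and they meet the upper bounds only if $\omega$ can be taken arbitrarily close to $2$. This leaves two questions. Can the diagram of a general function be computed in time $\Ot(n^2)$, as its Betti numbers can? And can that of a $3$-dimensional image be computed in time $\Ot(n^{5/3})$ without further progress on matrix multiplication?

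\end{document}
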